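\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tail}{Tail}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Sharp gradient regularity]{The sharp range of gradient regularity for nonlocal double phase equations}
\author{Claude}
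\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exponents $1<p\le q<\infty$ and $s,t\in(0,1)$ for which bounded weak solutions of the nonlocal double phase equation, with an arbitrary symmetric modulating coefficient $0\le a\in C^{0,\alpha}(\R^d\times\R^d)$, have a H\"older continuous gradient. This happens if and only if
\[
p(1-s)<1+\alpha\qquad\text{and}\qquad tq\le sp+\alpha+\frac{(sp-d)_+}{p-1}(q-p),
\]
where the second inequality must be strict when $p=q$. The coefficient need not be translation invariant, and the solution is not assumed to be differentiable. As a special case, fractional $p$-harmonic functions are locally $C^{1,\beta}$ for all $1<p<2$ and all $s\in(0,1)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the interior regularity of the gradient for the nonlocal double phase equation
\begin{equation}\label{main}
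\mathrm{P.V.}\int_{\R^d}\left(\frac{J_p(u(x)-u(y))}{|x-y|^{d+sp}}+a(x,y)\frac{J_q(u(x)-u(y))}{|x-y|^{d+tq}}\right)dy=f(x),
\end{equation}
where $J_n(\tau)=|\tau|^{n-2}\tau$ and
\[
d\ge1,\qquad 1<p\le q<\infty,\qquad s,t\in(0,1),\qquad a(x,y)\ge0 .
\]
Both the growth and the order of the operator change on the zero set of $a$. The equation is due to De Filippis and Palatucci \cite{DP}, who raised the question of higher regularity. It is modelled on Zhikov's equation \cite{Zhi}
\begin{equation}\label{local}
\operatorname{div}\big(|Du|^{p-2}Du+a(x)|Du|^{q-2}Du\big)=0 .
\end{equation}

\subsection{Overview of related literature}

For the fractional $p$-Laplacian, local boundedness and H\"older continuity were proved in \cite{DKP}, and Lipschitz estimates in \cite{BT,BS}. Giovagnoli, Jesus and Silvestre \cite{GJS} obtained $C^{1,\beta}$ regularity for $2\le p<2/(1-s)$. Giovagnoli and Jesus \cite{GJ} then allowed $f\in C^{0,\alpha}$, in the range $2\le p<(1+\alpha)/(1-s)$, and showed that the upper bound is optimal. For $1<p<2$, Zhang \cite{Z} proved $C^{1,\beta}$ regularity of globally bounded solutions of the homogeneous equation when $d\ge2$ and $sp>p-1$.

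For \eqref{local} with $a\in C^{0,\alpha}$, Colombo and Mingione \cite{CM1,CM2} showed that bounded minimizers are $C^{1,\beta}$ if $q\le p+\alpha$. For $C^{0,\gamma}$ minimizers it suffices that $q<p+\alpha/(1-\gamma)$, see \cite{BCM}. In the opposite direction, Balci, Diening and Surnachev \cite{BDS} found a Lavrentiev gap when $q>p+\alpha\max\{1,\frac{p-1}{d-1}\}$. Nonlocal examples of such a gap appear in \cite{Bal}.

For \eqref{main}, H\"older continuity was established in \cite{DP} and, for $s\le t$ and $tq\le sp+\alpha$, by Byun, Ok and Song \cite{BOS}. The closest earlier work is that of Fang and Zhang \cite{FZ}. Their main theorem estimates the $C^{1,\beta}$ norm of a solution that is already known to be $C^1$. It requires $f=0$, a Lipschitz and translation invariant coefficient, and
\begin{equation}\label{FZ}
2\le p<q,\quad s\le t,\quad p(1-s)\le1,\quad q(1-t)<1,\quad tq\le sp+\min\{1,q-p\}.
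\end{equation}
They announce the removal of the $C^1$ assumption for a later paper. Translation invariance makes $a(x,x)$ constant, so it excludes a change of phase from one point to another.

\subsection{Our main results}

Let $\alpha\in(0,1]$. We assume the following of the coefficient.
\begin{itemize}
\item[$(A_1)$] Symmetry: $a(x,y)=a(y,x)$.
\item[$(A_2)$] Boundedness: $0\le a\le\|a\|_\infty$.
\item[$(A_3)$] H\"older continuity: $|a(x,y)-a(x',y')|\le[a]_\alpha(|x-x'|+|y-y'|)^\alpha$.
\end{itemize}
Set $\|a\|_\alpha=\|a\|_\infty+[a]_\alpha$ and $\gamma_d=(sp-d)_+/(p-1)\in[0,1)$. The conditions on the exponents are:
\begin{itemize}
\item[$(H_1)$] $p(1-s)<1+\alpha$;
\item[$(H_2)$] $tq\le sp+\alpha+\gamma_d(q-p)$, with strict inequality if $p=q$.
\end{itemize}
Weak solutions and tails are defined in Section \ref{sec2}.

\begin{theorem}\label{thm1}
Assume $(A_1)$--$(A_3)$, $(H_1)$ and $(H_2)$. Let $u$ be a weak solution of \eqref{main} in $B_2$ with
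\[
M:=\|u\|_{L^\infty(B_2)}+\Tail_{p-1,sp}(u;2)+\Tail_{q-1,tq}(u;2)+\|f\|_{C^{0,\alpha}(B_2)}^{1/(p-1)}<\infty .
\]
Then $u\in C^{1,\beta}(B_1)$ and $\|u\|_{C^{1,\beta}(B_1)}\le CM$. The constants $\beta\in(0,1)$ and $C$ depend only on $d,s,t,p,q,\alpha$ and an upper bound for $M^{q-p}\|a\|_\alpha$.
\end{theorem}

The main step is the following nonlocal counterpart of the result of \cite{BCM} quoted above.

\begin{theorem}\label{thm2}
Assume $(A_1)$--$(A_3)$ and $(H_1)$, and let $\gamma\in(0,1]$ satisfy
\[
tq<sp+\alpha+\gamma(q-p).
\]
If $f\in C^{0,\alpha}(B_2)$ and $u\in C^{0,\gamma}(B_2)$ is a weak solution of \eqref{main} in $B_2$, then $\|u\|_{C^{1,\beta}(B_1)}\le C$. Here $\beta>0$ and $C$ depend only on $d,s,t,p,q,\alpha,\gamma$ and upper bounds for $\|a\|_\alpha$, $\|f\|_{C^{0,\alpha}(B_2)}$, $\|u\|_{C^{0,\gamma}(B_2)}$ and the two tails of $u$.
\end{theorem}

The range of Theorem \ref{thm1} cannot be enlarged, even at an endpoint.

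\begin{theorem}\label{thm3}
Suppose that $(H_1)$ or $(H_2)$ fails. Then there are a coefficient satisfying $(A_1)$--$(A_3)$ and a weak solution $u\in L^\infty(B_2)$ of \eqref{main} in $B_2$, with $f=0$, such that $u\notin C^{1,\beta}(B_1)$ for every $\beta>0$.
\end{theorem}

Taking $a\equiv0$, $q=p$ and $t=s$ in Theorem \ref{thm1} gives the next statement. For $p\ge2$ it is the result of \cite{GJS,GJ}. For $p<2$ it removes the restrictions of \cite{Z}.

\begin{corollary}
If $1<p<(1+\alpha)/(1-s)$, locally bounded weak solutions of $(-\Delta_p)^su=f\in C^{0,\alpha}$ are locally $C^{1,\beta}$. In particular, fractional $p$-harmonic functions are locally $C^{1,\beta}$ for all $1<p<2$ and $s\in(0,1)$.
\end{corollary}

\begin{remark}
Conditions \eqref{FZ} imply $(H_1)$ and $(H_2)$ with $\alpha=1$. By Remark \ref{visc}, the solutions considered in \cite[Theorem 1.1]{FZ} are weak solutions, so Theorem \ref{thm1} applies to them. As $s,t\to1$, condition $(H_2)$ formally becomes $q\le p+\alpha\max\{1,\frac{p-1}{d-1}\}$, the threshold of \cite{BDS}.
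\end{remark}

\begin{remark}
The exponent $\beta$ comes from compactness and is not explicit. Theorem \ref{thm3} concerns the class of all $C^{0,\alpha}$ coefficients. It does not decide what happens for a particular coefficient, such as $a\equiv0$, when $p(1-s)\ge2$.
\end{remark}

The proof never differentiates the equation. Wherever a Lipschitz bound is almost attained, a blow-up shows that the solution is close to a nonconstant affine function. We then show that this closeness persists at all \emph{larger} scales on which the bound holds (Proposition \ref{key}). This one fact yields both the Lipschitz estimate and the H\"older continuity of the gradient.

Several ingredients have precedents. The alternative between decay of the gradient and flatness, and the De Giorgi iteration on measures of level sets with barriers, come from \cite{GJS}; see also \cite{CCV}. Linearization about an affine function is Savin's method \cite{Sav}, used for the fractional $p$-Laplacian in \cite{Z,LZ}. Lemma \ref{rig1} extends a rigidity lemma of \cite{Z}, see also \cite{LW}, and its touching argument is that of \cite{KKL}. A Liouville theorem for Lipschitz solutions also plays a central part in \cite{Z}. Blow-ups with controlled growth follow \cite{Ser}, and freezing $a$ at its infimum follows \cite{CM1}.

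The paper is arranged as follows. Section \ref{sec2} fixes the notation, and Section \ref{sec3} contains the De Giorgi lemmas. Blow-up limits are studied in Section \ref{sec4}. Theorem \ref{thm2} is proved in Section \ref{sec5}, with one lemma postponed to Section \ref{sec6}. Sections \ref{sec7} and \ref{sec8} prove Theorems \ref{thm1} and \ref{thm3}.

\section{Preliminaries}\label{sec2}

In double integrals we write $z=x-y$ and $\delta w=w(x)-w(y)$. We set $P=\min\{1,p-1\}$ and $Q=\max\{1,q-1\}$. For $n>1$,
\begin{equation}\label{J}
|J_n(\tau+\tau')-J_n(\tau)|\approx(|\tau|+|\tau'|)^{n-2}|\tau'| .
\end{equation}
If $\kk(z)=|z|^{-d-\sigma}\mathbf 1_{\{\rho\le|z|<\rho'\}}$, $|h|\le R/4$ and $\omega\ge0$, polar coordinates give
\begin{equation}\label{ker}
\int_{R\le|z|<2R}|\kk(z+h)-\kk(z)|\,\omega(z/|z|)\,dz\le C|h|R^{-1-\sigma}\|\omega\|_{L^1(\mathbb S^{d-1})}.
\end{equation}
The tail is $\Tail_{n,\sigma}(u;R)=\big(\int_{B_R^c}|u|^n|y|^{-d-\sigma}dy\big)^{1/n}$.

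For $\lambda\ge0$ and a bounded symmetric $b\ge0$, put
\[
\cA_{\lambda,b}(x,y,\tau)=\lambda\frac{J_p(\tau)}{|x-y|^{d+sp}}+b(x,y)\frac{J_q(\tau)}{|x-y|^{d+tq}},\qquad \cA=\cA_{1,a}.
\]
We often omit the arguments $x,y$. The \emph{energy} of $w$ in $E$ is $\iint_{E\times E}\cA_{\lambda,b}(\delta w)\delta w$. A \emph{test function} in $\Omega$ is a bounded function with compact support in $\Omega$ and finite energy in $\R^d$.

\begin{definition}
A function $u\in L^\infty(B_R)$ with $\Tail_{p-1,sp}(u;R)+\Tail_{q-1,tq}(u;R)<\infty$ is a weak solution of \eqref{main} in $B_R$ if it has finite energy in compact subsets of $B_R$ and $\frac12\iint\cA(\delta u)\delta\varphi=\int f\varphi$ for all test functions $\varphi$ in $B_R$.
\end{definition}

If $A(y,x,-\tau)=-A(x,y,\tau)$, we write $\cL_\rho[A]w=f$ in $\Omega$ to mean that
\[
\frac12\iint_{|z|<\rho}A(x,y,\delta w)\,\delta\varphi=\int f\varphi\qquad\text{for all test functions $\varphi$ in }\Omega .
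\]

For $\gamma\in[0,1]$ and $\Lambda\ge1$, let $\cS_\gamma(\Lambda)$ be the set of weak solutions in $B_5$, for any $a$ satisfying $(A_1)$--$(A_3)$ and any $f$, such that
\[
\|u\|_{C^{0,\gamma}(B_5)}+\Tail_{p-1,sp}(u;5)+\Tail_{q-1,tq}(u;5)+\|a\|_\alpha+\|f\|_{C^{0,\alpha}(B_5)}\le\Lambda .
\]
Here $C^{0,0}=L^\infty$. Constants may depend on $\Lambda$ and the exponents. By dilation and covering, an estimate on a fixed small ball for all $\Lambda$ and all $u\in\cS_\gamma(\Lambda)$ gives the same estimate on compact subsets of any domain. Such estimates can therefore be chained.

\begin{lemma}\label{far}
If $u\in\cS_\gamma(\Lambda)$, then $\cL_1[\cA]u=F$ in $B_3$, where $|F|\le C$ and
\[
|F(x)-F(x')|\le C\big(|x-x'|^\alpha+|x-x'|^{\gamma P}\big).
\]
\end{lemma}

\begin{proof}
We have $F(x)=f(x)-\int_{|x-y|\ge1}\cA(x,y,u(x)-u(y))\,dy$. Replace $x$ by $x'$ first in $a$, then in $u$, then in the kernels. By the tail bounds, the three changes are at most $C|x-x'|^\alpha$, $C|u(x)-u(x')|^P$ and $C|x-x'|$. For the last one, note that the kernels jump only inside $B_5$, where $u$ is bounded.
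\end{proof}

We record the effect of rescaling. Given $x_0\in B_2$, a small $r>0$, $m>0$ and $a_0\ge0$, let
\[
N=m^{p-1}r^{-sp}+a_0m^{q-1}r^{-tq},\qquad \lambda_1=m^{p-1}r^{-sp}/N,\qquad\lambda_2=1-\lambda_1,
\]
and $b(x,y)=a(x_0+rx,x_0+ry)\,m^{q-1}r^{-tq}/N$. For any constant $c$, the function $v(x)=(u(x_0+rx)-c)/m$ satisfies
\begin{gather}
\cL_{1/r}[\cA_{\lambda_1,b}]v=F(x_0+r\,\cdot)/N\quad\text{in }B_{1/r},\label{resc}\\
b(x,y)-\lambda_2=\lambda_1m^{q-p}r^{sp-tq}\big(a(x_0+rx,x_0+ry)-a_0\big).\label{bdiff}
\end{gather}

\begin{remark}\label{visc}
Let $p\ge2$, $f=0$, and let $a$ be translation invariant. Then a locally Lipschitz viscosity solution in the sense of \cite{FZ} is a weak solution. To see this, fix a small $\rho$ and let $F_\rho(x)=-\int_{|x-y|\ge\rho}\cA(\delta u)\,dy$, a continuous function. Let $u^\eps$ be a local sup-convolution of $u$. At a point $x$ where $u^\eps$ is twice differentiable, with maximizer $x^\eps$, we have $u(x^\eps+z)-u(x^\eps)\le u^\eps(x+z)-u^\eps(x)$ for $|z|<\rho$. Testing at $x^\eps$ with a paraboloid on shrinking balls gives
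\[
\mathrm{P.V.}\int_{|x-y|<\rho}\cA(\delta u^\eps)\,dy\le F_\rho(x^\eps).
\]
By semiconvexity and the evenness of the kernels, the truncated integrals are uniformly bounded above. Fatou's lemma then gives $\cL_\rho[\cA]u^\eps\le F_\rho+o(1)$ against nonnegative test functions. Let $\eps\to0$, using the uniform Lipschitz bound, and repeat the argument for $-u$.
\end{remark}

\section{Improvement of oscillation}\label{sec3}

This section provides De Giorgi lemmas that apply both to a solution and to its difference with a nondegenerate function. Let $0\le\lambda\le\Lambda$, and let $0\le b\le\Lambda$ be symmetric on $B_6\times B_6$. Assume that $\lambda\ge1/\Lambda$ or $b\ge1/\Lambda$. Put
\begin{equation}\label{AG}
A(\tau)=\frac{\cA_{\lambda,b}(\delta\ell+\eps\tau)-\cA_{\lambda,b}(\delta\ell)}{\eps},\qquad G=\frac{b'(x,y)J_q(\delta\ell)}{\eps|z|^{d+tq}},
\end{equation}
where $b'$ is symmetric and $0\le b'\le\min\{b,\eps^2\}$. We allow two situations.
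\begin{itemize}
\item[(U)] $\ell=0$ and $\eps=1$.
\item[(S)] $0<\eps\le1$, and $\ell$ is $1$-Lipschitz in $B_6$ with $\partial_e\ell\ge\frac12$ for a unit vector $e$. Moreover $sp>p-2$, and also $tq>q-2$ if $\lambda<1/\Lambda$.
\end{itemize}
Throughout the section, $w$ is bounded, has finite energy in $B_6$, and solves
\[
\cL_4[A+G]w=f\quad\text{in }B_2
\]
with $f$ bounded. The function $-w$ solves an equation of the same kind. Constants depend only on $d,s,t,p,q,\Lambda$, and not on $\eps$.

By \eqref{J}, $A(\tau)$ has the sign of $\tau$ and $|A(\tau)|\approx g(|\tau|)$, where
\[
g(\tau)=g(x,y,\tau)=\lambda\frac{(|\delta\ell|+\eps\tau)^{p-2}\tau}{|z|^{d+sp}}+b\frac{(|\delta\ell|+\eps\tau)^{q-2}\tau}{|z|^{d+tq}}.
\]
There is $\nu>0$ such that, for $\theta\in(0,1]$, $x\in B_2$, $\rho\le4$ and $E\subset B_\rho(x)$,
\begin{gather}
\theta^Qg(\tau)\le g(\theta\tau)\le\theta^Pg(\tau),\label{g1}\\
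\int_{B_\rho(x)}g(|z|)|z|\,dy\le C\rho^\nu,\qquad \int_Eg(1)\,dy\ge c\rho^{-\nu}\big(|E|/\rho^d\big)^Q.\label{g2}
\end{gather}
Indeed, \eqref{g1} is immediate, and so is \eqref{g2} in case (U). In case (S),
\[
|\{y\in B_\rho(x):|\delta\ell|\le\tau\}|\le C\tau\rho^{d-1}.
\]
For $n\in\{p,q\}$ with $n<2$, this gives $\int_{B_\rho(x)}|\delta\ell|^{n-2}dy\le C\rho^{d+n-2}$. The first bound in \eqref{g2} follows by summing over dyadic annuli. For the second, use the phase whose coefficient is at least $1/\Lambda$. If its exponent $n$ is at most $2$, then $(|\delta\ell|+\eps)^{n-2}\ge c$. If $n>2$, then $|\delta\ell|\ge c|E|\rho^{1-d}$ on half of $E$, and we use $sp>p-2$ or $tq>q-2$.

\begin{lemma}\label{cacc}
Let $\phi$ be $L$-Lipschitz in $B_6$, and suppose that $\varphi=(w-\phi)_+$ has compact support in $B_2$. Then
\[
c\iint_{\delta\varphi>0,\,|z|<4}g\big(\delta(w-\phi)\big)\,\delta\varphi\le\int f\varphi+C\big(L^{1+P}+L^{1+Q}+\iota\big)\,|\{\varphi>0\}|,
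\]
where $\iota=0$ if $G=0$ and $\iota=1$ otherwise.
\end{lemma}

\begin{proof}
Testing with $\varphi$ gives $\iint_{\delta\varphi>0,\,|z|<4}(A(\delta w)+G)\delta\varphi=\int f\varphi$. Where $\delta\varphi>0$ we have $\varphi(x)>0$ and $T:=\delta(w-\phi)\ge\delta\varphi$. Treating the cases $T\ge2L|z|$ and $T<2L|z|$ separately, we get
\[
A(\delta w)\delta\varphi\ge c\,g(T)\delta\varphi-Cg(L|z|)L|z| .
\]
Similarly, for $\theta\in(0,1]$, the cases $\theta\eps\tau\ge|\delta\ell|$ and $\theta\eps\tau<|\delta\ell|$ give
\[
|G|\tau\le2\theta^Pg(\tau)\tau+\theta^{-1}|z|^{q-d-tq}.
\]
Take $\tau=\delta\varphi$ and $\theta$ small, and integrate using \eqref{g1} and \eqref{g2}.
\end{proof}

\begin{lemma}\label{DG1}
Let $\phi_0$ be $\Lambda$-Lipschitz, with $w-\phi_0\le\Lambda$ in $B_6$ and $f\le\Lambda$ on $\{w>\phi_0\}$. There are $c,n>0$ such that, for $\theta\in(0,1]$,
\[
|\{w>\phi_0\}\cap B_{3/2}|\le c\theta^{n}\quad\Longrightarrow\quad w\le\phi_0+\theta\ \text{ a.e.\ in }B_1.
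\]
\end{lemma}

\begin{proof}
Let $r_j=1+2^{-j-1}$ and $D_j=\{w>\phi_0+\theta(1-2^{-j})\}\cap B_{r_j}$. Apply Lemma \ref{cacc} with
\[
\phi=\phi_0+\theta(1-2^{-j})+2^{j+2}\Lambda\dist(\cdot,B_{r_{j+1}}).
\]
Then $\varphi=0$ off $D_j$, and $\varphi\ge\theta2^{-j-1}$ on $D_{j+1}$. On the left-hand side keep only $x\in D_{j+1}$ and $y\in B_\rho(x)\setminus D_j$, where $|B_\rho|=2|D_j|$. By \eqref{g1} and \eqref{g2},
\[
|D_{j+1}|\le C\theta^{-Q-1}4^{j(Q+1)}|D_j|^{1+\nu/d}.
\]
Hence $|D_j|\to0$ provided $|D_0|\le c\theta^{(Q+1)d/\nu}$.
\end{proof}

\begin{lemma}\label{DG2}
Let $G=0$, $w\le1$ in $B_6$ and $|\{w\le0\}\cap B_2|\ge\mu>0$. There is $\eps_*(\mu)\in(0,1)$, and for each $\theta\in(0,\frac12)$ there is $\theta'(\mu,\theta)>0$, such that
\[
f\le\eps_*\ \text{ on }\{w>1-\theta\}\quad\Longrightarrow\quad w\le1-\theta'\ \text{ a.e.\ in }B_1 .
\]
\end{lemma}

\begin{proof}
For $j$ with $2^{-j}\le\theta$, let $R_j=\frac32+\frac1{4j}$ and $D_j=\{w>1-2^{-j}\}\cap B_{R_j}$. Apply Lemma \ref{cacc} with
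\[
\phi=1-2^{-j}+2^{-j}\min\{1,4j(j+1)\dist(\cdot,B_{R_{j+1}})\}.
\]
If $\varphi(x)>0$ and $w(y)\le0$, then $\delta(w-\phi)\ge\frac12$. So the left-hand side is at least $c\mu^Q\int\varphi$, which absorbs $\int f\varphi$ when $\eps_*$ is small. Since $\varphi\ge2^{-j-1}$ on $D_{j+1}$, we obtain
\[
|D_{j+1}|\le C(\mu)\,j^{2+2P}2^{-jP}|D_j| .
\]
Thus $|D_j|$ decays faster than any power of $2^{-j}$. For some $j=j(\mu,\theta)$, Lemma \ref{DG1} with $\phi_0=1-2^{-j}$ gives $w\le1-2^{-j-1}$ in $B_1$.
\end{proof}

\begin{lemma}\label{comp}
Let $|w|\le\Lambda$ in $B_6$ and $\osc_{B_2}f\le\Lambda$. Then $|f|\le C$ in $B_2$, and
\[
\iint_{B_1\times B_1}g(|\delta w|)|\delta w|\le C,\qquad \iint_{B_1\times B_1,\,|z|<\rho}|A(\delta w)|\,|z|\le C\rho^{\nu/(Q+1)}\quad(\rho\le 2).
\]
The set of all such $w$ is precompact in $L^1(B_{1/2})$.
\end{lemma}

\begin{proof}
Use Lemma \ref{cacc} with $\phi=-\Lambda-1+(4\Lambda+2)\dist(\cdot,B_1)$, so that $\varphi\ge1$ in $B_1$. The left-hand side is nonnegative, so $\int f\varphi\ge-C$ and hence $f\ge-C$. The same argument for $-w$ gives $f\le C$. Lemma \ref{cacc} now yields the first integral bound. The second follows from \eqref{g2} and
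\[
g(\tau)|z|\le\theta g(\tau)\tau+\theta^{-Q}g(|z|)|z|,\qquad \theta=\min\{1,\rho^{\nu/(Q+1)}\}.
\]

For $\tau\in(0,1)$ and $\rho<\frac12$, let $E_x=\{y\in B_\rho(x):|\delta w|>\tau\}$. The first bound and \eqref{g2} give $\int_{B_{1/2}}(|E_x|/\rho^d)^Qdx\le C(\tau)\rho^\nu$. Hence the $L^1(B_{1/2})$ distance between $w$ and its averages over balls of radius $\rho$ is at most $C\tau+C(\tau)\rho^{\nu/Q}$. For fixed $\rho$ these averages are bounded and equi-Lipschitz, which proves precompactness.
\end{proof}

\section{Rigidity of blow-up limits}\label{sec4}

In Sections \ref{sec4}--\ref{sec6} we assume $(H_1)$ and fix $\gamma_*\in(0,1)$ with $tq<sp+\alpha+\gamma_*(q-p)$. Define $\kappa,\eta>0$ by
\begin{gather*}
8\kappa=\min\big\{sp+\alpha+\gamma_*(q-p)-tq,\ \ sp-(p-2)_+,\ \ sp+\alpha-(p-1),\ \ tq\big\},\\
\eta=\min\{\kappa/(5q),\,1-\gamma_*\}.
\end{gather*}
Let $\gamma\in[\gamma_*,1-\eta]$. We call the $q$-phase \emph{active} if $\gamma(q-p)+sp-tq<4\kappa$. In the rescaling \eqref{resc} we take $a_0=a(x_0,x_0)$ if it is active, and $a_0=0$ otherwise. So $\lambda_2=0$ unless the $q$-phase is active. The definitions give
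\begin{equation}\label{order}
sp-\gamma(p-2)_+\ge4\kappa,\qquad\text{and}\qquad tq-\gamma(q-2)_+\ge4\kappa\ \text{ if the $q$-phase is active}.
\end{equation}
If $\gamma=1-\eta$, the same inequalities hold with $1$ in place of $\gamma$ and $3\kappa$ in place of $4\kappa$. Estimates with constant coefficients will be written for the $p$-phase only. By \eqref{order}, an active $q$-phase is handled in the same way.

A \emph{blow-up sequence} consists of $u_k\in\cS_\gamma(\Lambda)$, $x_k\in B_2$, $r_k\to0$ and $m_k$ with
\[
r_k^{\gamma+2\eta}\le m_k\le Cr_k^\gamma .
\]
We write $v_k=(u_k(x_k+r_k\,\cdot)-c_k)/m_k$, and $\lambda_{1,k},\lambda_{2,k},b_k$ for the coefficients in \eqref{resc}. We pass to subsequences without mention. In particular $\lambda_{i,k}\to\lambda_i$.

\begin{lemma}\label{freeze}
Fix $L,\rho\ge1$. For large $k$ we have $|b_k-\lambda_{2,k}|\le Cr_k^\kappa$ on $B_{L+\rho}\times B_{L+\rho}$, and
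\[
\cL_\rho[\cA_{\lambda_{1,k},b_k}]v_k=F_k-T_k\quad\text{in }B_L,\qquad T_k(x)=\int_{\rho\le|x-y|<1/r_k}\cA_{\lambda_{1,k},\lambda_{2,k}}(\delta v_k)\,dy,
\]
with $\osc_{B_L}F_k\le Cr_k^\kappa$. Here $C$ depends also on $L$ and $\rho$.
\end{lemma}

\begin{proof}
Drop the index $k$, call the centre $x_0$, and put $\hat a=a-a_0$. Whether or not the $q$-phase is active,
\[
|\hat a|+\varrho^\alpha\le C\varrho^{4\kappa+tq-sp-\gamma(q-p)}\qquad\text{on }B_\varrho(x_0)\times B_\varrho(x_0),\quad \varrho\le C .
\]
With \eqref{bdiff}, this proves the first claim. Next, $F_k=(F-H)(x_0+r\,\cdot)/N$, where
\[
H(x)=\int_{\rho r\le|z|<1}\hat a(x,x+z)\frac{J_q(u(x)-u(x+z))}{|z|^{d+tq}}\,dz .
\]
Let $\mu=\gamma(p-1)-sp$. Then $\alpha-\mu\ge8\kappa$ and $\gamma P-\mu\ge8\kappa$. By $(A_3)$, \eqref{J} and the $C^{0,\gamma}$ bound on $u$,
\[
\osc_{B_{Lr}(x_0)}H\le C\int_r^1\varrho^{4\kappa+\mu}\Big[\Big(\frac r\varrho\Big)^\alpha+\Big(\frac r\varrho\Big)^{\gamma P}\Big]\frac{d\varrho}\varrho\le Cr^{\mu+4\kappa}.
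\]
Lemma \ref{far} gives the same bound for $F$. Finally, $N\ge m^{p-1}r^{-sp}\ge r^{\mu+2\eta(p-1)}$.
\end{proof}

Write $\cA_\infty(z,\tau)$ for $\cA_{\lambda_1,\lambda_2}$. The limit operator may diverge at infinity, so the limit equation only holds modulo constants. We call a continuous function $v$ of locally finite energy an \emph{entire solution} if $|\delta v|\le C\max\{1,|z|\}^{\gamma+\eta}$ and, for every $\rho>0$, $\cL_\rho[\cA_\infty]v=f_\rho$ in $\R^d$ with
\begin{equation}\label{entire}
f_\rho(x')-f_\rho(x)=\int_{|z|\ge\rho}\big[\cA_\infty(z,v(x)-v(x+z))-\cA_\infty(z,v(x')-v(x'+z))\big]dz .
\end{equation}
By \eqref{J} and \eqref{order}, this integral converges absolutely and $f_\rho$ is continuous.

\begin{lemma}\label{limit}
Suppose that $|v_k(x)|\le C\max\{1,|x|\}^{\gamma+2\eta}$ in $B_{2/r_k}$, that $v_k\to v$ locally uniformly, and that $|\delta v|\le C\max\{1,|z|\}^{\gamma+\eta}$. Then $v$ is an entire solution.
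\end{lemma}

\begin{proof}
Let $\Gamma=\gamma+2\eta$, $L\ge3$ and $\rho\ge16L$. Split $T_k$ into dyadic shells $|y|\approx R$. By \eqref{J}, \eqref{ker} and \eqref{order},
\[
\osc_{B_L}T_k\le C(L)\sum_{R\ge\rho/2}\big(R^{\Gamma(p-2)_+-sp}+R^{\Gamma(p-1)-1-sp}\big)\le C(L)\rho^{-\kappa}.
\]
Move the interactions with $4\le|z|<\rho$ to the right-hand side and apply Lemma \ref{comp}, case (U), around each point of $B_{L-2}$. It shows that $F_k-T_k$ is bounded, that the energies of $v_k$ are locally bounded, and that the region near the diagonal contributes uniformly little to the weak formulation with a smooth test function.

So $v$ has locally finite energy, and we may pass to the limit. We get $\cL_\rho[\cA_\infty]v=f_\rho$ in $B_{L-2}$, with $\osc f_\rho\le C(L)\rho^{-\kappa}$. General test functions follow by mollification, since the coefficients are constant. For $0<\rho_0<\rho$,
\[
f_{\rho_0}=f_\rho-\int_{\rho_0\le|z|<\rho}\cA_\infty(z,v(\cdot)-v(\cdot+z))\,dz .
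\]
Letting $\rho\to\infty$ gives \eqref{entire} for $\rho_0$.
\end{proof}

\begin{lemma}\label{rig1}
Let $\psi(\varrho)=\theta\varrho^{\gamma_1}+(1-\theta)\varrho^\gamma$ with $\theta\in[0,1]$ and $\gamma<\gamma_1\le1$. Let $v$ be an entire solution with $|\delta v|\le\psi(|z|)$, and suppose that equality holds at two distinct points. Then $\theta=\gamma_1=1$, and $v$ is affine with $|\nabla v|=1$.
\end{lemma}

\begin{proof}
Let $v(\bar x)-v(\bar y)=\psi(|h|)$ with $h=\bar x-\bar y\ne0$. Put
\[
\phi(x)=v(\bar y)+\psi(|x-\bar y|)+|x-\bar x|^2 .
\]
Near $\bar x$, the function $\phi$ is smooth and $|\nabla\phi|\ge c>0$. Subtract the odd term $\cA_\infty(z,-\nabla\phi(x)\cdot z)$ and use \eqref{J} together with the integrability of $|e\cdot\omega|^{p-2}$ on the sphere. This gives
\[
\Big|\int_{\rho'<|z|<\rho}\cA_\infty(z,\phi(x)-\phi(x+z))\,dz\Big|\le o(1)\qquad\text{as }\rho\to0,
\]
uniformly in $\rho'<\rho$ and in $x$ near $\bar x$.

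The test function $\varphi=(v-\phi+\eps)_+$ is nonzero and supported in $\overline B_{\sqrt\eps}(\bar x)$. By monotonicity,
\[
\int f_\rho\varphi\ge\frac12\iint_{|z|<\rho}\cA_\infty(\delta\phi)\delta\varphi\ge-o(1)\int\varphi .
\]
Letting $\eps\to0$ gives $f_\rho(\bar x)\ge-o(1)$. In the same way $f_\rho(\bar y)\le o(1)$.

Now take $(x,x')=(\bar x,\bar y)$ in \eqref{entire}. The integrand is nonnegative, because $v(\bar x+z)-v(\bar y+z)\le\psi(|h|)$. Letting $\rho\to0$ shows that it vanishes. Thus $v(x+h)-v(x)=\psi(|h|)$ for all $x$. It follows that $2\psi(|h|)\le\psi(2|h|)$, which forces $\psi(\varrho)=\varrho$. Finally,
\[
v(x)-v(y)=v(x+nh)-v(y)-n|h|\le|x-y+nh|-n|h|\longrightarrow(x-y)\cdot h/|h|
\]
as $n\to\infty$. Exchanging $x$ and $y$ gives equality.
\end{proof}

\begin{lemma}\label{rig2}
Let $\gamma=1-\eta$, and let $v$ be a $1$-Lipschitz entire solution. If $v$ is $C^1$ near $0$ and $|\nabla v(0)|=1$, then $v$ is affine.
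\end{lemma}

\begin{proof}
Let $e=\nabla v(0)$. A dilation only changes the nonzero weights $\lambda_i$, so we may assume that $v\in C^1(B_7)$ and $\partial_ev\ge\frac12$ there. For $0<h<1$ put
\[
w_h(x)=1-\frac{v(x+he)-v(x)}h\ge0 .
\]
Fix $x\in B_2$, and let $y_0=hw_h(x)e$ and $U(z)=v(x)-v(x+z)$. Since $|he-y_0|=v(x+he)-v(x)$, the Lipschitz bound gives
\[
v(x+he)-v(x+he+z)\ge U(z+y_0).
\]
Insert this in \eqref{entire}, truncate the kernel at a large radius, and shift the variable $z$ by $y_0$. As $|U(z)|\le|z|$, estimate \eqref{ker} yields
\begin{equation}\label{kill}
f_4(x+he)-f_4(x)\le C|y_0|\sum_{j\ge0}2^{j(p-2-sp)}\le Chw_h(x).
\end{equation}

Suppose that $\partial_ev\not\equiv1$ in $B_2$. Then there are $\theta,\mu\in(0,1)$ with $|\{w_h\ge\theta\}\cap B_2|\ge\mu$ for all small $h$. Put $w=1-w_h/\theta\le1$ and $\eps=h\theta$. Up to a constant, $v(\cdot+he)=v+\eps w$. Subtracting the equations of $v(\cdot+he)$ and $v$, we see that $w$ falls under case (S) with $\ell=v$ and $G=0$. By \eqref{kill}, its right-hand side is at most $C(1-w)$.

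Lemma \ref{DG2} now gives $w_h(0)\ge c>0$ for all small $h$, contradicting $w_h(0)\to0$. Hence $v(e)-v(0)=1$, and Lemma \ref{rig1} applies.
\end{proof}

\section{H\"older continuity of gradient}\label{sec5}

This section proves Theorem \ref{thm2}. Unless stated otherwise, $\gamma=1-\eta$ and $u\in\cS_\gamma(\Lambda)$. For $x_0\in B_2$ and $r\le2$, let $\ell_{x_0,r}$ be a best affine approximation of $u$ in $L^\infty(B_r(x_0))$. Denote its slope by $\xi(x_0,r)$ and the error by $E(x_0,r)$. Put
\[
K(x_0,r)=\max\Big\{1,\sup_{r\le R\le2}R^{-1-\eta}E(x_0,R)\Big\}.
\]
Clearly $|\xi(x_0,r)|\le Cr^{\gamma-1}$. Summing over dyadic scales gives, for $r\le R\le2$,
\begin{equation}\label{dyadic}
R\,|\xi(x_0,R)-\xi(x_0,r)|+\|u-\ell_{x_0,r}\|_{L^\infty(B_R(x_0))}\le CK(x_0,r)R^{1+\eta}.
\end{equation}
The next lemma improves flatness. Its proof occupies Section \ref{sec6}.

\begin{lemma}\label{flat}
There is $\eps_0>0$ such that $K(x_0,r)r^\eta\le\eps_0|\xi(x_0,r)|$ implies $K(x_0,r/2)=K(x_0,r)$.
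\end{lemma}

\begin{corollary}\label{flatcor}
There is $\eps_1>0$ with the following property. Let $x_0\in B_{3/2}$, $r\le\frac12$, $K=K(x_0,r)$ and $\xi=\xi(x_0,r)$. If $Kr^\eta\le\eps_1|\xi|$, then $u\in C^{1,\eta}(B_{r/2}(x_0))$ and
\[
\|\nabla u-\xi\|_{L^\infty(B_{r/2}(x_0))}+r^\eta[\nabla u]_{C^{0,\eta}(B_{r/2}(x_0))}\le CKr^\eta .
\]
\end{corollary}

\begin{proof}
For $x\in B_{r/2}(x_0)$ we have $K(x,r/2)\le CK$ and $|\xi(x,r/2)-\xi|\le CKr^\eta$. Suppose that $K(x,2^{-j}r)=K(x,r/2)$ for some $j\ge1$. Then \eqref{dyadic} gives $|\xi(x,2^{-j}r)-\xi|\le CKr^\eta\le|\xi|/2$, so Lemma \ref{flat} applies at $(x,2^{-j}r)$ if $\eps_1$ is small. By induction, $E(x,R)\le CKR^{1+\eta}$ for all $R\le2$. Campanato's criterion finishes the proof.
\end{proof}

We now carry flatness from small scales to large ones.

\begin{proposition}\label{key}
Let $u_k\in\cS_\gamma(\Lambda)$, $x_k\in B_{3/2}$, $0<h_k=|x_k-y_k|\le R_k\to0$ and $M_k\ge R_k^{\eta/2}$. Let $\psi_k(\varrho)=\varrho+\tau_k\varrho^\gamma$ with $\tau_k\ge0$. Assume that:
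\begin{itemize}
\item[(a)] for each $L$, $|\delta u_k|\le(1+o(1))M_k\psi_k(|z|)$ on $B_{LR_k}(x_k)\times B_{LR_k}(x_k)$;
\item[(b)] $|u_k(x)-u_k(x_k)|\le CM_k\psi_k(|x-x_k|)\max\{1,|x-x_k|/R_k\}^{\eta/2}$ in $B_2(x_k)$;
\item[(c)] $|u_k(y_k)-u_k(x_k)|\ge(1-o(1))M_k\psi_k(h_k)$.
\end{itemize}
Then, along a subsequence, $K(x_k,R_k)R_k^\eta=o(M_k)$ and $|\xi(x_k,R_k)|/M_k\to1$.
\end{proposition}

\begin{proof}
\emph{Step 1: the smallest scale.} Blow up at $x_k$ with $r_k=h_k$, $m_k=M_k\psi_k(h_k)$ and $c_k=u_k(x_k)$. By (c), $m_k\le Ch_k^\gamma$, so this is a blow-up sequence. By (a), it converges locally uniformly to a function with modulus $\theta\varrho+(1-\theta)\varrho^\gamma$, where $\theta=\lim h_k/\psi_k(h_k)$. By (b) and Lemma \ref{limit}, the limit is an entire solution, and by (c) it attains its modulus. Lemma \ref{rig1} shows that it is linear with unit slope and that $\theta=1$. In particular, $\psi_k(r\varrho)/r\le\varrho+o(1)\varrho^\gamma$ uniformly for $r\ge h_k$.

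\emph{Step 2: a criterion for flatness.} Let $r_k\in[h_k,R_k]$ and $v_k=(u_k(x_k+r_k\,\cdot)-u_k(x_k))/(M_kr_k)$. Suppose that $v_k$ converges locally uniformly to a linear function with unit slope. We claim that, for any $r_k'\in[r_k,2r_k]$,
\begin{equation}\label{flatseq}
K(x_k,r_k')r_k^\eta=o(M_k),\qquad|\xi(x_k,r_k')|/M_k\to1 .
\end{equation}
Indeed, for $R=\varrho r_k$ with $\varrho\ge1$, the quantity $r_k^\eta R^{-1-\eta}E(x_k,R)/M_k$ tends to $0$ locally uniformly in $\varrho$. By (b), it is also at most $C\varrho^{-\eta/2}$. Moreover $r_k^\eta/M_k\le R_k^{\eta/2}\to0$. This proves the first assertion, and the second is clear.

\emph{Step 3: the largest flat scale.} Call $r$ \emph{good} if
\[
K(x_k,r)r^\eta\le\eps_1|\xi(x_k,r)|\qquad\text{and}\qquad M_k/2\le|\xi(x_k,r)|\le2M_k .
\]
By Steps 1 and 2, $h_k$ is good for large $k$, and Corollary \ref{flatcor} gives $|\nabla u_k(x_k)|/M_k\to1$.

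Let $r_k$ be the largest good number of the form $2^jh_k$ in $[h_k,R_k]$, and define $v_k$ as in Step 2. Goodness gives $M_kr_k\le Cr_k^\gamma$, so we have a blow-up sequence. By (a), (b) and Lemma \ref{limit}, $v_k$ converges to a $1$-Lipschitz entire solution $v$. By Corollary \ref{flatcor}, $v_k$ is bounded in $C^{1,\eta}(B_{1/2})$. Hence $v$ is $C^1$ near $0$ and $|\nabla v(0)|=1$. Lemma \ref{rig2} shows that $v$ is linear, so \eqref{flatseq} holds. Then $2r_k$ is good for large $k$, and maximality forces $2r_k>R_k$. Take $r_k'=R_k$ in \eqref{flatseq}.
\end{proof}

\begin{proposition}\label{lip}
If $u\in\cS_{\gamma_*}(\Lambda)$, then $\|u\|_{C^{0,1}(B_{1/2})}\le C$.
\end{proposition}

\begin{proof}
Let $\gamma\in[\gamma_*,1-\eta]$ and $\gamma<\gamma_1\le\gamma+\eta$. It suffices to bound $\|u\|_{C^{0,\gamma_1}(B_{1/2})}$ for $u\in\cS_\gamma(\Lambda)$, since finitely many such steps reach the exponent $1$. For $\tau>0$ the quantity
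\[
S(u,\tau)=\sup_{x\ne y\in B_1}\min\{1-|x|,1-|y|\}\frac{|u(x)-u(y)|}{|x-y|^{\gamma_1}+\tau|x-y|^\gamma}
\]
is finite. We show that it is bounded independently of $u$ and $\tau$.

Suppose that $S_k=S(u_k,\tau_k)\to\infty$. Choose pairs $x_k,y_k$ that attain $S_k$ up to a factor $1-o(1)$, with $d_k:=1-|x_k|\le1-|y_k|$. Put
\[
h_k=|x_k-y_k|,\qquad M_k=S_k/d_k,\qquad\psi_k(\varrho)=\varrho^{\gamma_1}+\tau_k\varrho^\gamma .
\]
Then (c) holds. Since $u_k$ is bounded, $h_k\le Cd_k/S_k$. With $R_k=d_kS_k^{-1/2}$ we have $h_k\le R_k=o(d_k)$, so (a) holds. Furthermore,
\[
|u_k(x)-u_k(x_k)|\le2M_k\psi_k(|x-x_k|)\qquad\text{in }B_2(x_k).
\]
For $|x-x_k|\le d_k/2$ this follows from the definition of $S_k$. Otherwise the right-hand side is at least $S_k/2\ge2\Lambda$. So (b) holds as well.

If $\gamma_1<1$, blow up as in Step 1 of Proposition \ref{key}. Here $h_k^{\gamma_1}\le m_k\le Ch_k^\gamma$. The limit is an entire solution that attains a modulus $\theta\varrho^{\gamma_1}+(1-\theta)\varrho^\gamma$, contradicting Lemma \ref{rig1}.

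If $\gamma_1=1$, then $\gamma=1-\eta$. Proposition \ref{key} gives $R_k|\xi(x_k,R_k)|\ge\frac12S_k^{1/2}\to\infty$, which contradicts the boundedness of $u_k$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm2}}]
Take $\gamma_*<1$ equal to, or slightly below, the exponent in the theorem. By Proposition \ref{lip} we may assume that $u\in\cS_1(\Lambda)$. We claim that there are $\beta\in(0,\eta/2]$ and $\Theta\ge1$ with the following property. If $x_0\in B_1$ and $r$ is the largest dyadic number in $(0,2]$ with $\Lip(u,B_r(x_0))>\Theta r^\beta$, then
\begin{equation}\label{claim}
u\in C^{1,\eta}(B_r(x_0))\qquad\text{and}\qquad r^\eta[\nabla u]_{C^{0,\eta}(B_r(x_0))}\le\Theta r^\beta .
\end{equation}

Otherwise there are counterexamples $u_k,x_{0,k},r_k$ with $\beta_k\to0$ and $\Theta_k\to\infty$. Put $M_k=\Theta_kr_k^{\beta_k}$ and $R_k=4r_k$. Since $M_k\le\Lambda$, we have $r_k\to0$. Choose distinct $x_k,y_k\in B_{r_k}(x_{0,k})$ with $|u_k(x_k)-u_k(y_k)|\ge M_k|x_k-y_k|$. By the maximality of $r_k$, and since $\Theta_k\ge\Lambda$,
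\[
\Lip(u_k,B_R(x_{0,k}))\le M_k(2R/r_k)^{\beta_k}\qquad\text{for }r_k\le R\le3 .
\]
Hence Proposition \ref{key} applies with $\tau_k=0$. Corollary \ref{flatcor} then gives
\[
R_k^\eta[\nabla u_k]_{C^{0,\eta}(B_{2r_k}(x_k))}=o(M_k).
\]
So \eqref{claim} holds for large $k$, a contradiction.

Now let $x_0\in B_1$ and let $R\le2$ be dyadic. If $R>r$, or if no such $r$ exists, then $|\nabla u|\le\Theta R^\beta$ a.e.\ in $B_R(x_0)$. If $R\le r$, then \eqref{claim} gives $\osc_{B_R(x_0)}\nabla u\le C\Theta r^\beta(R/r)^\eta$. In both cases $\osc_{B_R(x_0)}\nabla u\le C\Theta R^\beta$, which proves the theorem.
\end{proof}

\section{Proof of Lemma \ref{flat}}\label{sec6}

Suppose that the lemma fails. Then there are $u_k,x_k,r_k$ such that, with $K_k=K(x_k,r_k)$ and $\xi_k=\xi(x_k,r_k)$,
\[
\eps_k:=K_kr_k^\eta/|\xi_k|\to0\qquad\text{and}\qquad K(x_k,r_k/2)>K_k .
\]
Since $K_k\ge1$ and $|\xi_k|\le Cr_k^{-\eta}$, we have $r_k^{2\eta}\le C\eps_k$. Thus $r_k\to0$ and $r_k^\kappa=o(\eps_k^2)$. After a rotation, $\xi_k=|\xi_k|e$ with $e$ fixed. The choice $m_k=|\xi_k|r_k$, $c_k=\ell_{x_k,r_k}(x_k)$ gives a blow-up sequence. By \eqref{dyadic},
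\[
v_k=e\cdot x+\eps_kw_k,\qquad|w_k(x)|\le C\max\{1,|x|\}^{1+\eta}\quad\text{in }B_{2/r_k}.
\]
We show that $w_k$ converges uniformly in $B_1$ to an affine function. This gives $E(x_k,R)=o(K_kr_k^{1+\eta})$ uniformly for $R\le r_k$, which is the desired contradiction.

\medskip\noindent\textbf{Step 1: the tail.} For $L\ge3$ and $\rho\ge16L$, we claim that the function $T_k$ of Lemma \ref{freeze} satisfies
\begin{equation}\label{tailflat}
\osc_{B_L}T_k\le C(L)\,\eps_k\rho^{-\kappa}.
\end{equation}
Drop the index $k$, and let
\[
\kk(z)=|z|^{-d-sp}\mathbf 1_{\{\rho\le|z|<1/r\}},\qquad \Delta(x,y)=J_p(v(x)-v(y))-J_p(e\cdot(x-y)).
\]
By oddness, the $p$-phase of $T(x)$ is $\lambda_1\int\Delta(x,y)\kk(x-y)\,dy$. For $x,x'\in B_L$ we must therefore estimate
\[
\int\Delta(x',y)\big(\kk(x-y)-\kk(x'-y)\big)dy+\int\big(\Delta(x,y)-\Delta(x',y)\big)\kk(x-y)\,dy .
\]
Consider a shell $R\le|y-x'|<2R$ with $R\ge\rho/2$, and put $W=\eps R^{1+\eta}$. With $\omega=(x'-y)/|x'-y|$, estimate \eqref{J} gives
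\[
|\Delta(x',y)|\le CWR^{p-2+\eta q}\big(1+|e\cdot\omega|^{p-2}\big).
\]
By \eqref{ker}, the shell contributes at most $CWR^{p-3+\eta q-sp}$ to the first integral.

For the second integral write
\[
\Delta(x,y)-\Delta(x',y)=J_p(X+h+Y+Y')-J_p(X+h)-J_p(X+Y)+J_p(X).
\]
Here $X=e\cdot(x'-y)$, $h=e\cdot(x-x')$, $Y=\eps(w(x')-w(y))$ and $Y'=\eps(w(x)-w(x'))$. So $|h|\le C$, $|Y|\le CW$ and $|Y'|\le C\eps$. With a large constant $C'$, the modulus of this expression is at most
\[
D(X)=C\begin{cases}
\eps|X|^{p-2}+W|X|^{p-3}&\text{if }|X|\ge C'(1+W),\\
W^{(p-2)_+}&\text{if }|X|<C'(1+W)\text{ and }W\ge1,\\
W\big(1+|X+h|^{p-2}+|X|^{p-2}\big)&\text{if }|X|<C'(1+W)\text{ and }W<1.
\end{cases}
\]
The first line follows from Taylor's formula. For the second, pair the first term with the third and the second with the fourth. For the third, pair the first term with the second and the third with the fourth. Since $W\le R^{1+\eta}$,
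\[
\int_{|X|\le2R}D(X)\,dX\le CWR^{(p-2)_++\eta q}.
\]
By Fubini's theorem, the shell contributes at most $CWR^{(p-2)_++\eta q-1-sp}$ to the second integral. Both contributions are at most $C\eps R^{-\kappa}$ by \eqref{order}. Summing over dyadic $R$ proves \eqref{tailflat}.

\medskip\noindent\textbf{Step 2: the limit equation.} Let $b_k^-$ be the infimum of $b_k$ on $B_{L+\rho}\times B_{L+\rho}$. Define $A_k,G_k$ by \eqref{AG} with $\lambda=\lambda_{1,k}$, $b=b_k$, $b'=b_k-b_k^-$, $\eps=\eps_k$ and $\ell=e\cdot x$. Then $b'=o(\eps_k^2)$ by Lemma \ref{freeze}. A linear function solves the truncated homogeneous equation with the constant coefficients $\lambda_{1,k},b_k^-$. Therefore
\[
\cL_\rho[A_k+G_k]w_k=f_k\quad\text{in }B_L,\qquad\osc_{B_L}f_k\le C(L)\rho^{-\kappa}+o(1).
\]
Away from the diagonal, $|A_k(\delta w_k)|+|G_k|\le C(1+|e\cdot z|^{p-2})$, which is locally integrable in $y$. So the interactions with $4\le|z|<\rho$ can be moved to the right-hand side, and case (S) applies around each point of $B_{L-2}$. By Lemma \ref{comp}, $f_k$ is bounded, and $w_k\to w$ in $L^1_{\rm loc}(\R^d)$ and a.e., where $|w|\le C\max\{1,|x|\}^{1+\eta}$.

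Almost everywhere, $A_k(\delta w_k)\to\cK(z)\delta w$, with
\[
\cK(z)=(p-1)\lambda_1\frac{|e\cdot z|^{p-2}}{|z|^{d+sp}}+(q-1)\lambda_2\frac{|e\cdot z|^{q-2}}{|z|^{d+tq}} .
\]
For $\varphi\in C_c^\infty(\R^d)$ and $\rho\le\infty$, put
\[
\cM_\rho\varphi(x)=\frac12\int_{|z|<\rho}\big(2\varphi(x)-\varphi(x+z)-\varphi(x-z)\big)\cK(z)\,dz .
\]
We pass to the limit in the equation, using dominated convergence away from the diagonal and Lemma \ref{comp} near it. The term $G_k$ contributes $o(\eps_k)$. If $\int\varphi=0$, the result is
\begin{equation}\label{lineq}
\Big|\int w\,\cM_\rho\varphi\Big|\le C(\varphi)\rho^{-\kappa}\qquad\text{for all large }\rho<\infty .
\end{equation}

\medskip\noindent\textbf{Step 3: $w$ is affine.} Let $\mathcal B=L^1(\R^d,(1+|x|)^{1+\eta}dx)$, a Banach algebra under convolution. Take $\varphi=\psi(\cdot+h)-\psi$ with $\psi\in C_c^\infty$, and let $\cK^\rho=\cK\mathbf 1_{\{|z|\ge\rho\}}\in L^1$. Then
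\[
\cM_\infty\varphi-\cM_\rho\varphi=\|\cK^\rho\|_{L^1}\varphi-\big(\cK^\rho(\cdot+h)-\cK^\rho\big)*\psi .
\]
Use \eqref{ker} and the elementary bound $\int_{|X|\le2R}\big||X+e\cdot h|^{p-2}-|X|^{p-2}\big|dX\le CR^{(p-2)_+}$. They give
\[
\int_{R\le|z|<2R}|\cK^\rho(z+h)-\cK^\rho(z)|\,dz\le CR^{-1-3\kappa}\qquad\text{for large }R .
\]
Hence $\cM_\rho\varphi\to H:=\cM_\infty\varphi$ in $\mathcal B$. Applying \eqref{lineq} to reflections and translates of $\varphi$ gives $w*H=0$.

The Fourier transform of $H$ is $\widehat\varphi(\zeta)\int(1-\cos\zeta\cdot z)\cK(z)\,dz$. Given $\zeta_0\ne0$, we can therefore choose $\psi$ and $h$ so that $\widehat H\ne0$ in a neighbourhood $V$ of $\zeta_0$. Let $\widehat\phi\in C_c^\infty(V)$. Choose $\widehat\chi\in C_c^\infty(V)$ with $0\le\widehat\chi\le1$ and $\widehat\chi=1$ on the support of $\widehat\phi$. With $\check H(x)=H(-x)$ and $\delta_0$ the Dirac mass, the element
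\[
Z=\delta_0-\chi+H*\check H
\]
has Fourier transform $1-\widehat\chi+|\widehat H|^2>0$.

Wiener's lemma for polynomial weights \cite{GRS} states that an element of $\delta_0+\mathcal B$ whose Fourier transform has no zeros is invertible in $\mathbb C\delta_0+\mathcal B$. Thus $\phi=Z^{-1}*H*\check H*\phi$, and so $w*\phi=0$. This shows that $\widehat w$ is supported at the origin. Hence $w$ is a polynomial, and its growth makes it affine.

\medskip\noindent\textbf{Step 4: uniform convergence.} For each $\theta>0$, $|\{|w_k-w|>\theta\}\cap B_{3/2}|\to0$. Apply Lemma \ref{DG1} to $\pm w_k$ with $\phi_0=\pm w+\theta$. It gives $|w_k-w|\le2\theta$ in $B_1$ for large $k$. This completes the proof.\qed

\section{H\"older continuity of bounded solutions}\label{sec7}

It remains to supply the initial regularity needed in Theorem \ref{thm2}. In this section $(H_1)$ is not used, and $a_0=a(x_0,x_0)$ in \eqref{resc}. We shall use one observation repeatedly. If $|b-\lambda_2|\le C\lambda_1$ on $B_L\times B_L$, then either $\lambda_1\ge c$ or $b\ge\frac14$ there, so case (U) applies.

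For $s\le t$ and $f=0$, the next result is essentially that of \cite{BOS}.

\begin{proposition}\label{hol1}
If $tq\le sp+\alpha$, there is $\gamma>0$ such that $\|u\|_{C^{0,\gamma}(B_1)}\le C$ for all $u\in\cS_0(\Lambda)$.
\end{proposition}

\begin{proof}
Fix $x_0\in B_1$. Let $r_j=6^{-j}r_0$ and $m_j=6^{-j\gamma}\Lambda$, with $r_0$ and $\gamma$ small. We construct nested intervals $I_j$ of length $2m_j$ such that $u\in I_j$ a.e.\ in $B_{6r_j}(x_0)\cap B_5$. For $j\le0$ take $I_j=[-m_j,m_j]$.

Given $I_j$ with $j\ge0$, let $w=\pm(u(x_0+r_j\,\cdot)-c)/m_j$, where $c$ is the midpoint of $I_j$. Choose the sign so that $w\le0$ on half of $B_2$. Then $|w|\le1$ in $B_6$, and $w(y)\le2|y|^\gamma-1$ for $6\le|y|\le2/r_j$. By \eqref{bdiff},
\[
|b-\lambda_2|\le C\lambda_1r_j^{sp+\alpha-tq}(|x|+|y|)^\alpha .
\]
So case (U) applies. Also, $b\,|z|^{-tq}\le|z|^{-tq}+C|z|^{-sp}$ for $x\in B_2$ and $4\le|z|<1/r_j$.

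Put $\omega(z)=\theta+2((2|z|)^\gamma-1)$, and assume $\gamma(p-1)\le sp$. By \eqref{resc}, on $B_2\cap\{w>1-\theta\}$ we have
\[
\cL_4[\cA_{\lambda_1,b}]w\le Cr_0^{sp}+C\int_{|z|\ge4}(\omega^{p-1}+\omega^{q-1})(|z|^{-d-sp}+|z|^{-d-tq})\,dz .
\]
This is less than $\eps_*$ once $r_0$, $\theta$ and $\gamma$ are small. Lemma \ref{DG2} gives $w\le1-\theta'$ in $B_1$. Decreasing $\gamma$ so that $6^{-\gamma}\ge1-\theta'/2$, we obtain $I_{j+1}$.
\end{proof}

\begin{proposition}\label{hol2}
Let $sp>d$ and $u\in\cS_0(\Lambda)$. Then $\|u\|_{C^{0,\gamma_d}(B_1)}\le C$. If $tq=sp+\alpha+\gamma_d(q-p)$, the same estimate holds with some exponent larger than $\gamma_d$.
\end{proposition}

\begin{proof}
\emph{Step 1: the flux across a level.} Let $v$ satisfy the hypotheses of Lemma \ref{comp} in case (U). For $l\in\R$ and $n>0$, let $T=\min\{(v-l)_+,n\}$. Let $\zeta$ be a Lipschitz cut-off function between $B_{1/2}$ and $B_{3/4}$. Test with $T\zeta$ and write $\delta(T\zeta)=\zeta(x)\delta T+T(y)\delta\zeta$. Lemma \ref{comp} gives
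\begin{equation}\label{trunc}
\iint_{B_{1/2}\times B_{1/2}}\cA_{\lambda,b}(\delta v)\,\delta T\le Cn .
\end{equation}
Take $l=0$, divide by $n$, and let $n\to0$. Doing the same for $-v$, we obtain
\begin{equation}\label{flux}
\iint_{B_{1/2}\times B_{1/2},\ v(x)v(y)\le0}|\cA_{\lambda,b}(\delta v)|\le C .
\end{equation}

Now let $v$ be a fixed dilation of $u$, so that $\lambda=1$. By Morrey's embedding, $v$ is continuous. By \eqref{trunc}, $[T]^p_{W^{s,p}(B_{1/2})}\le Cn$. Choose $l=v(y)$ and $n=v(x)-v(y)>0$. Then Morrey's inequality gives $n^p\le Cn|x-y|^{sp-d}$, which is the first assertion.

\emph{Step 2: record scales.} From now on $tq=sp+\alpha+\gamma_d(q-p)$, and we may assume that $u\in\cS_{\gamma_d}(\Lambda)$. Fix $\gamma'=\gamma_d+\sigma\le1$ with $0<\sigma(q-1)\le d/2$. For $x_0\in B_1$, put $\bar u=u-u(x_0)$ and
\[
\Theta(r)=\max\Big\{1,\sup_{r\le R\le2}R^{-\gamma'}\sup_{B_R(x_0)}|\bar u|\Big\},\qquad
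\Phi(R)=\iint_{B_R(x_0)^2,\ \bar u(x)\bar u(y)\le0}|\cA(\delta u)| .
\]
Let $r_0$ be a small dyadic number. Call a dyadic $r\le r_0$ a \emph{record} if $\Theta(r/2)>\Theta(r)$. At a record, rescale with $m=\Theta(r)r^{\gamma'}\le Cr^{\gamma_d}$ and $c=u(x_0)$. Then
\[
v(0)=0,\qquad|v|\le\max\{1,|x|\}^{\gamma'},\qquad\sup_{B_1}|v|\ge\tfrac12,\qquad|b-\lambda_2|\le C\lambda_1(|x|+|y|)^\alpha .
\]
We have $\gamma'(p-1)-sp\le-d/2$ and $\gamma'(q-1)+\alpha-tq\le-d/2$. So, for $x\in B_2$, the interactions with $|y|\ge L$ in \eqref{resc} are $O(L^{-d/2})$. Also $|F|/N\le Cr^{d/2}$. The lemmas of Section \ref{sec3} apply around each point $y$, with constants depending on $|y|$.

By symmetry, assume that $\sup_{B_1}v\ge\frac12$. Lemma \ref{DG1} gives $|\{v>\frac14\}\cap B_{3/2}|\ge\mu>0$. We claim that there are $L\ge6$ and $\mu'>0$, independent of $x_0$ and $r$, such that
\begin{equation}\label{neg}
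|\{v\le0\}\cap B_{L+2}|\ge\mu' .
\end{equation}
Let $0<\theta''\le\theta$. If \eqref{neg} fails for a sufficiently small $\mu'=\mu'(L,\theta'')$, then Lemma \ref{DG1} gives $v\ge-\theta''$ in $B_L$. The function $w=1-4(v+\theta'')$ is then at most $1$ in $B_6$, and it is negative where $v>\frac14$. It solves an equation of type (U). On $\{w>1-\theta\}$, the right-hand side of that equation is at most
\[
C\big(\theta^{p-1}+L^{-d/2}+r_0^{d/2}\big).
\]
Choose $\theta$, $L$ and then $r_0$ so that this is less than $\eps_*(\mu)$. Lemma \ref{DG2} gives $4\theta''=1-w(0)\ge\theta'$. This is false for $\theta''=\min\{\theta,\theta'/8\}$, which proves \eqref{neg}.

\emph{Step 3: hole filling.} Choose $\varrho\le\frac12$ with $|B_\varrho|\le\mu/2$, and let $L'=L+2$. Consider the pairs with $x\in B_{3/2}\setminus B_\varrho$, $v(x)>\frac14$, $y\in B_{L'}$ and $v(y)\le0$. Together with \eqref{flux}, they show that at every record
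\[
\Phi(\varrho r)\le CNr^d,\qquad\Phi(L'r)-\Phi(\varrho r)\ge cNr^d\ge c\,(\Theta(r)r^\sigma)^{p-1}.
\]
Hence $\Phi(\varrho r)\le\vartheta\,\Phi(L'r)$ with $\vartheta<1$. Also $\Phi(L'r_0)\le C$, by \eqref{flux} for a fixed dilation of $\bar u$. Since records are dyadic, iteration shows that the $j$-th record $r_j$ satisfies $\Theta(r_j)r_j^\sigma\le C\vartheta_1^j$, for some $\vartheta_1<1$.

Finally, $\Theta(r/2)\le2\Theta(r)$ for every $r$. If a dyadic $r\le r_0$ has exactly $j$ records above it, then
\[
\Theta(r)r^\sigma\le C\min\{\vartheta_1^j,2^jr^\sigma\}\le Cr^{\sigma'}
\]
for some $\sigma'>0$. Thus $\sup_{B_r(x_0)}|\bar u|\le Cr^{\gamma_d+\sigma'}$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm1}}]
The function $u/M$ solves \eqref{main} with coefficient $M^{q-p}a$ and right-hand side $M^{1-p}f$. So we may assume that $M=1$. Use Proposition \ref{hol1} if $sp\le d$, and Proposition \ref{hol2} if $sp>d$. In view of $(H_2)$, we obtain an interior $C^{0,\gamma}$ estimate for some $\gamma>0$ with $tq<sp+\alpha+\gamma(q-p)$. Theorem \ref{thm2} concludes the proof.
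\end{proof}

\section{Necessity of the conditions}\label{sec8}

In both constructions we prescribe $u$ first. We then choose $a$ so that the $q$-phase cancels
\[
U(x):=(-\Delta_p)^su(x)=\mathrm{P.V.}\int_{\R^d}\frac{J_p(u(x)-u(y))}{|x-y|^{d+sp}}\,dy .
\]

\begin{proposition}\label{ex1}
Let $p(1-s)\ge1+\alpha$, and let $u_0\in C_c^1(B_3)$ have a Dini continuous gradient, with $|u_0|\le1$. Then $u_0$ agrees in $B_3$ with a bounded weak solution of \eqref{main} in $B_2$, for $f=0$ and some $a$ satisfying $(A_1)$--$(A_3)$. Unless $\alpha=1$ and $p(1-s)=2$, it suffices that $u_0$ be Lipschitz.
\end{proposition}

\begin{proof}
Let $0\le\chi\in C_c^\infty(B_2)$ equal $1$ on $B_1$, and let $|e|=1$. Put
\[
u=u_0+n\chi(\cdot-10e)-2\chi(\cdot+10e).
\]
Since $p-1>sp$, the integral $U$ converges absolutely. For large $n$ we have $U<0$ in $B_3$. For $h=|x-x'|\le1$, estimate \eqref{J} gives
\[
|U(x)-U(x')|\le Ch^{p-1-sp}+Ch^P\Big(1+\int_h^1\varrho^{(p-2)_+-sp-1}d\varrho\Big).
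\]
Since $P+(p-2)_+=p-1$, this is at most $Ch^\alpha$, except when $\alpha=1$ and $p(1-s)=2$. In that case let $\omega$ be the modulus of continuity of $\nabla u$. Then \eqref{J} gives instead the bound $Ch(1+\int_0^1\omega(\varrho)\varrho^{-1}d\varrho)$. So $U\in C^{0,\alpha}$ in all cases.

Take a nonzero $0\le\chi_0\in C_c^\infty(B_1(-10e))$, and $0\le\zeta\in C_c^\infty(B_3)$ equal to $1$ on $B_2$. Put
\[
a_1(x)=\frac{-\zeta(x)U(x)}{(u(x)+2)^{q-1}\int\chi_0(y)|x-y|^{-d-tq}dy},\qquad a(x,y)=a_1(x)\chi_0(y)+a_1(y)\chi_0(x).
\]
Then $a$ satisfies $(A_1)$--$(A_3)$. Since $u=-2$ on the support of $\chi_0$, the $q$-phase equals $-U$ in $B_2$.
\end{proof}

\begin{proposition}\label{ex2}
Let $\gamma_d<\gamma<\min\{1,\frac{sp}{p-1}\}$ and $tq\ge sp+\alpha+\gamma(q-p)$. Then $u(x)=x_1|x|^{\gamma-1}$ is a weak solution of \eqref{main} in $B_2$, for $f=0$ and some $a$ satisfying $(A_1)$--$(A_3)$.
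\end{proposition}

\begin{proof}
Put $\mu=\gamma(p-1)-sp\in(-d,0)$ and $\alpha'=tq-sp-\gamma(q-p)\ge\alpha$. Both tails of $u$ are finite, because $\mu<0$ and $\gamma(q-1)-tq=\mu-\alpha'<0$. Summing over dyadic annuli shows that $u\in W^{s,p}_{\rm loc}$, because $\gamma+\mu+d>0$.

\emph{Step 1: the $p$-phase.} Substitute $x=\Psi(X)=X|X|^{1/\gamma-1}$. Then $u=X_1$, and the Jacobian is $\mathsf j(X)=\gamma^{-1}|X|^{d/\gamma-d}$. Away from the origin, $(-\Delta_p)^su=U$ in the weak sense, where
\[
U(\Psi(X))=\frac12\int J_p(Z_1)\big[H(X,-Z)-H(X,Z)\big]dZ,\quad H(X,Z)=\frac{\mathsf j(X+Z)}{|\Psi(X+Z)-\Psi(X)|^{d+sp}} .
\]
Let $X$ range over a compact subset of $\R^d\setminus\{0\}$. For small $Z$, Taylor's formula shows that the bracket and its $X$-gradient are $O(|Z|^{1-d-sp})$. For large $Z$ they are $O(|Z|^{-d-sp/\gamma})$, and $sp/\gamma>p-1$. In between we use $\Psi\in C^1$ and $\mathsf j\in W^{1,1}_{\rm loc}$. So $U$ is locally Lipschitz away from $0$. It is also odd and homogeneous of degree $\mu$.

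The weak equation holds across the origin as well. Indeed, let $\zeta$ be a cut-off function equal to $1$ near $0$, let $\zeta_\eps=\zeta(\cdot/\eps)$, and let $\varphi$ be a test function. Then
\[
\iint\frac{|\delta u|^{p-1}|\delta(\zeta_\eps\varphi)|}{|z|^{d+sp}}\le\iint\frac{|\delta u|^{p-1}|\delta\varphi|\,\zeta_\eps(x)}{|z|^{d+sp}}+C\|\varphi\|_\infty\eps^{\mu+d}\longrightarrow0,
\]
and $U$ is locally integrable.

\emph{Step 2: the coefficient.} Let $0\le\chi\in C_c^\infty(\{u>2\})$ have integral $1$, and put
\[
V(x)=\int_0^\infty\varrho^{\mu-1}\big[\chi(x/\varrho)-\chi(-x/\varrho)\big]d\varrho .
\]
The function $V$ is odd, homogeneous of degree $\mu$, and smooth away from $0$. Replacing $\chi$ by $n^{-d}\chi(\cdot/n)$ multiplies $V$ by $n^{-d-\mu}$. We may therefore assume that $|\mathbb S^{d-1}|\,|V|\le1$ on the unit sphere. On the sphere define
\[
h_\pm=C_0\pm\tfrac12(U+C_1V),\qquad C_0=\max_{\mathbb S^{d-1}}|U|,\quad C_1=C_0|\mathbb S^{d-1}| .
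\]
These functions are nonnegative and Lipschitz, and each has integral $C_1$. Let
\[
\Gamma_0(x,y)=|x|^{\mu-d}\Big[h_-\Big(\frac x{|x|}\Big)\chi\Big(\frac{-y}{|x|}\Big)-h_+\Big(\frac x{|x|}\Big)\chi\Big(\frac y{|x|}\Big)\Big],\qquad\Gamma(x,y)=\Gamma_0(x,y)-\Gamma_0(y,x).
\]
Direct integration gives $\int\Gamma_0(x,y)\,dy=-U(x)-C_1V(x)$ and $\int\Gamma_0(y,x)\,dy=-C_1V(x)$. Hence $\int\Gamma(x,y)\,dy=-U(x)$.

On the support of $\Gamma$ we have $|x|\approx|y|\approx|x-y|$ and $|\delta u|\approx|x|^\gamma$. Moreover $\Gamma\,\delta u\ge0$. Therefore
\[
a(x,y)=\Gamma(x,y)\,|x-y|^{d+tq}/J_q(\delta u),
\]
extended by zero, is symmetric and nonnegative. It is homogeneous of degree $\alpha'\ge\alpha$ and Lipschitz on the unit sphere of $\R^{2d}$, so it is locally $C^{0,\alpha}$. Multiply it by a symmetric cut-off function equal to $1$ on a large ball. This gives $(A_1)$--$(A_3)$ without changing $a(x,\cdot)$ for $x\in B_2$.

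Since $\mu>-d$, the function $\Gamma$ is locally integrable in $\R^{2d}$. So $u$ has locally finite energy, and the $q$-phase equals $-U$ weakly in $B_2$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm3}}]
If $(H_1)$ fails, apply Proposition \ref{ex1} to a function $u_0$ that equals $x_1\log^{-2}(1/|x|)$ near the origin. If $(H_2)$ fails, Proposition \ref{ex2} applies with $\gamma$ slightly larger than $\gamma_d$. It gives a solution that is not even Lipschitz.
\end{proof}

\end{document}
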